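# Bernstein–Sato polynomials of simple elliptic discriminants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Bernstein–Sato polynomial of the discriminant of a simple elliptic hypersurface singularity. The result is a special case of a formula for the square of the Weyl–Kac denominator, valid for every irreducible root system, which is the elliptic counterpart of Opdam's formula for finite Weyl groups. We also show that the simple and the simple elliptic singularities are the only isolated hypersurface singularities whose discriminant satisfies the logarithmic comparison theorem.

## 1. Introduction

The discriminant in the base of a miniversal deformation of an isolated hypersurface singularity is one of the basic examples of a free divisor ([Sa80], [Lo84]). For a simple singularity it is the discriminant of a finite Weyl group $W$. If $d_1,\dots,d_r$ are the degrees of $W$, its Bernstein–Sato polynomial is

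$$b_W(s)=\prod_{i=1}^{r}\prod_{j=1}^{d_i-1}\Big(s+\frac12+\frac{j}{d_i}\Big).\tag{1}$$

This formula, for all Weyl groups, was conjectured by Yano and Sekiguchi [YS79] and proved by Opdam [Op89]. Some related free divisors in three variables are treated in [NS09]. To our knowledge, the Bernstein–Sato polynomial of the discriminant has not been determined for any non-simple singularity.

The first cases to consider are the simple elliptic singularities $\widetilde E_6,\widetilde E_7,\widetilde E_8$ of [Sa74], because every non-simple singularity deforms to one of them. Their discriminants lie in spaces of dimension $8$, $9$ and $10$. All logarithmic vector fields vanish along the curve that parametrizes the modulus, so these divisors are not Koszul. The description of $\mathcal D[s]f^s$ in [CN02] and the symmetry theorem of [NM15] therefore do not apply to them.

Looijenga [Lo78] described these discriminants by theta functions, and his construction makes sense for any reduced irreducible root system $R$. Let $r$ be the rank, $W$ the Weyl group and $h$ the dual Coxeter number of $R$. The $W$-invariant theta functions form a polynomial algebra in generators $t_0,\dots,t_r$ over the holomorphic functions on the upper half plane $\mathbb H$. The square of the Weyl–Kac denominator is thus a function $\Delta(t_0,\dots,t_r,\tau)$ on $\mathbb C^{r+1}\times\mathbb H$, which we call the *elliptic discriminant* of $R$. Our main result reads as follows.

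**Theorem 1.1** (see Theorem 4.5 below). *For every $\tau_0\in\mathbb H$, the Bernstein–Sato polynomial of $\Delta$ at $(0,\tau_0)$ is*

$$\prod_{i=1}^{r}\prod_{j=1}^{d_i-1}\Big(s+\frac12+\frac{j}{d_i}\Big)\cdot\prod_{k=0}^{2h-1}\Big(s+\frac12+\frac{k}{2h}\Big).$$

For $R=E_6,E_7,E_8$ this is the Bernstein–Sato polynomial of the discriminant of $\widetilde E_6,\widetilde E_7,\widetilde E_8$, for every value of the modulus. It follows that a singularity is simple if and only if $-\frac12$ is not a root for its discriminant (Corollary 5.1). Notice that $-\frac12$ is a root in Theorem 1.1 while $-\frac32$ is not. This is the only failure of the symmetry about $-1$, and it is caused by the modulus.

The proof has two parts. In Section 2 we obtain an upper bound from logarithmic Spencer complexes. We combine the duality method of [CN05] and [NM15] with a reduction to weight zero, as in [CMN96]. At $s=-\frac12$ the complex has non-holonomic cohomology. Its dual is therefore shifted, and this removes the root $-\frac32$. Section 3 shows that elliptic discriminants satisfy the hypotheses of this bound.

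In Section 4 we obtain the matching lower bound from integrals of theta functions over a compact torus. The main point is to find a theta function of small level whose integral has a pole of maximal order. We find it with an identity that goes back to Heckman [He91].

In the last section we return to singularities and prove a complementary statement.

**Theorem 1.2** (see Theorem 5.3 below). *The discriminant of an isolated hypersurface singularity satisfies the logarithmic comparison theorem if and only if the singularity is simple or simple elliptic.*

The "if" part follows from known results ([CMN96], [CMN23]). What we add is the converse.

Throughout, $\mathcal O$ and $\mathcal D$ are the sheaves of holomorphic functions and of differential operators on a complex manifold. For a function $f$ we put $\mathcal N=\mathcal D[s]f^s/\mathcal D[s]f^{s+1}$. The Bernstein–Sato polynomial $b_{f,x}(s)$ is the minimal polynomial of $s$ on the stalk $\mathcal N_x$. It does not change if $f$ is multiplied by a unit or if dummy variables are added. It is divisible by $b_{f,x'}(s)$ for all $x'$ near $x$.

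## 2. Spencer complexes and duality

Let $X$ be a manifold of dimension $n$, and let $D\subset X$ be a free divisor with reduced equation $f$. The logarithmic vector fields form a Lie–Rinehart algebra $\mathcal L=\mathrm{Der}(-\log D)$, with enveloping algebra $\mathcal V\subset\mathcal D$.

Let $\mathcal M$ be an $\mathcal O$-flat right $\mathcal V$-module and $\mathcal E$ a left $\mathcal V$-module. Then $\mathcal M\otimes_{\mathcal O}\mathcal E$ is a right $\mathcal V$-module, with $(m\otimes e)\xi=m\xi\otimes e-m\otimes\xi e$. The derived tensor product $\mathcal M\otimes^{\mathbf L}_{\mathcal V}\mathcal E$ is computed by the *Spencer complex*

$$(\mathcal M\otimes_{\mathcal O}\mathcal E)\otimes_{\mathcal O}\textstyle\bigwedge^{\bullet}\mathcal L ,$$

with the Chevalley–Eilenberg differential. For $\xi\in\mathcal L$, Cartan's formula says that exterior multiplication by $\xi$ is a homotopy between zero and the map

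$$v\otimes\omega\longmapsto v\xi\otimes\omega-v\otimes[\xi,\omega].\tag{2}$$

For $\gamma\in\mathbb C$ we put

$$\mathcal C(\gamma)=\mathcal D\otimes^{\mathbf L}_{\mathcal V}\big(\mathcal Of^{\gamma}/\mathcal Of^{\gamma+1}\big).$$

This complex has coherent cohomology. The module $\mathcal H^0\mathcal C(\gamma)$ is the quotient of $\mathcal D$ by the left ideal generated by $f$ and the operators $\xi-\gamma\,\xi(f)/f$, $\xi\in\mathcal L$. Hence it surjects onto $\mathcal N/(s-\gamma)\mathcal N$, and

$$b_{f,x}(\gamma)=0\ \Longrightarrow\ \mathcal H^0\mathcal C(\gamma)_x\neq0.\tag{3}$$

We use two known results. Write $\mathbb D$ for the left-module version of $R\mathcal Hom_{\mathcal D}(-,\mathcal D)[n]$.

- **(D)** For every integrable logarithmic connection $\mathcal E$ there is an isomorphism $\mathbb D(\mathcal D\otimes^{\mathbf L}_{\mathcal V}\mathcal E)\cong\mathcal D\otimes^{\mathbf L}_{\mathcal V}\mathcal E^*(D)$, natural in $\mathcal E$ ([CN05, §3]).
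- **(Q)** If $D$ is locally quasi-homogeneous, then $\mathcal D[s]\otimes^{\mathbf L}_{\mathcal V[s]}\big(\mathcal O[s]f^s/\mathcal O[s]f^{s+1}\big)\cong\mathcal N$ ([CN02], [CN09]; for this formulation see [NMS19, §3]).

Applying (D) to the inclusion $\mathcal Of^{\gamma+1}\subset\mathcal Of^{\gamma}$ and taking cones gives

$$\mathcal C(-\gamma-2)\cong\mathbb D\,\mathcal C(\gamma)[1].\tag{4}$$

In particular, $\mathcal H^0\mathcal C(-\gamma-2)$ is the left module associated with $\mathcal Ext^{n+1}_{\mathcal D}(\mathcal C(\gamma),\mathcal D)$. In the situation of (Q), $\mathcal C(\gamma)$ is the cone of $s-\gamma$ on $\mathcal N$, so it is acyclic at $x$ whenever $b_{f,x}(\gamma)\neq0$.

For the rest of this section, $X$ is open in $\mathbb C^{r+1}\times\mathbb C$, with coordinates $(t_0,\dots,t_r,\tau)$, so that $n=r+2$. We put $Z=\{t=0\}$ and fix $x\in Z$. We give $t_i$ a weight $n_i\in\mathbb Z_{>0}$ and $\tau$ the weight $0$, and we set

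$$E=\sum_i n_it_i\partial_{t_i},\qquad \nu=\sum_i n_i .$$

Our hypotheses are the following.

- **(H1)** $E(f)=\ell f$ with $\ell\in\mathbb Z_{>0}$, and $\mathcal L$ has a basis $E,\xi_0,\dots,\xi_r$ such that $[E,\xi_i]=m_i\xi_i$ with $m_i\in\mathbb Z_{>0}$.
- **(H2)** $D\setminus Z$ is locally quasi-homogeneous. There is a polynomial $b_0(s)$, with all roots in the open interval $(-2+\nu/\ell,\,-\nu/\ell)$, that is divisible by $b_{f,x'}(s)$ for all $x'\notin Z$.

**Proposition 2.1.** *Assume (H1) and (H2), and let $\gamma\in\mathbb R$. If $\gamma>-\nu/\ell$, then $\mathcal C(\gamma)_x$ is acyclic. If $\gamma=-\nu/\ell$, its cohomology is concentrated in degrees $-1$ and $0$, and in both degrees it is isomorphic to $\mathcal D_x/\mathcal D_x(t_0,\dots,t_r)$.*

*Proof.* Let $\gamma\ge-\nu/\ell$. By (H2) and (Q), the cohomology of $\mathcal C(\gamma)$ is supported on $Z$. From now on we work with stalks at $x$.

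Consider the $(\mathcal D_Z,\mathcal D)$-bimodule

$$\mathcal T=\mathcal D\Big/\sum_i\partial_{t_i}\mathcal D=\bigoplus_{p\ge0}\partial_\tau^p\,\mathcal O .$$

By Kashiwara's lemma, a coherent module $M$ supported on $Z$ has the form $\mathbb C[\partial_t]\otimes M_0$, where $M_0$ is the $\mathcal D_Z$-module of elements killed by all $t_i$. Hence $\mathcal T\otimes^{\mathbf L}_{\mathcal D}M=M_0$. The modules $(\mathcal H^j\mathcal C(\gamma))_0$ are therefore the cohomology modules of the Spencer complex

$$K=\big(\mathcal T\otimes_{\mathcal O}(\mathcal O/f)f^\gamma\big)\otimes_{\mathcal O}\textstyle\bigwedge^\bullet\mathcal L .$$

Let $g\in\mathcal O$ have weight $w$. Since $E=\sum_i n_i\partial_{t_i}t_i-\nu$, we have $(\partial_\tau^pg)E=-(\nu+w)\,\partial_\tau^pg$ in $\mathcal T$. Let $\omega$ be a wedge product of basis vectors of $\mathcal L$, of weight $w'$. The map (2) for $\xi=E$ then multiplies $\partial_\tau^pg\otimes f^\gamma\otimes\omega$ by

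$$-(\ell\gamma+\nu+w+w').$$

It follows that $K$ is the direct sum of two subcomplexes: the part with $w+w'=0$, and the convergent series of terms with $w+w'>0$. On the second one the map (2) is invertible, because $\ell\gamma+\nu\geq0$. As it is also homotopic to zero, this subcomplex is acyclic.

Since all $n_i$ and $m_i$ are positive and $f$ vanishes on $Z$, the first subcomplex is

$$\mathcal D_Z\otimes E\xrightarrow{\ -(\ell\gamma+\nu)\ }\mathcal D_Z ,$$

in degrees $-1$ and $0$. Both statements follow, because $M_0\cong\mathcal D_Z$ means that $M\cong\mathcal D/\mathcal D(t_0,\dots,t_r)$. ∎

**Corollary 2.2.** *Under (H1) and (H2), no real number $\gamma\le-2+\nu/\ell$ is a root of $b_{f,x}(s)$.*

*Proof.* By (3) it suffices to show that $\mathcal H^0\mathcal C(\gamma)_x=0$. For $\gamma<-2+\nu/\ell$ this follows from (4) and Proposition 2.1.

For $\gamma=-2+\nu/\ell$ we have to show that $\mathrm{Ext}^{n+1}(\mathcal C(-\nu/\ell)_x,\mathcal D_x)=0$. The module $\mathcal D_x/\mathcal D_x(t_0,\dots,t_r)$ has a Koszul resolution of length $r+1=n-1$, and it occurs only in degrees $-1$ and $0$. So the Ext groups vanish in degrees greater than $n$. ∎

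**Theorem 2.3.** *Under (H1) and (H2), the polynomial $b_{f,x}(s)$ divides*

$$b_0(s)\prod_{0\le k<2(\ell-\nu)}\Big(s+\frac{\nu+k}{\ell}\Big).$$

*Proof.* The section $v=b_0(s)[f^s]$ of $\mathcal N$ is supported on $Z$, so its germ at $x$ is killed by a power of the ideal $(t_0,\dots,t_r)$. Let $F_k\subset\mathcal N_x$ be the $\mathcal D_x[s]$-submodule generated by the $t^Iv$ with $t^I$ of weight at least $k$. Then $v\in F_0$, and $F_k=0$ for large $k$.

If $t^I$ has weight exactly $k$, then

$$(\ell s+\nu+k)\,t^Iv=\sum_i n_i\partial_{t_i}t_i\,t^Iv\in F_{k+1}.$$

Hence $(\ell s+\nu+k)F_k\subset F_{k+1}$, and $b_{f,x}(s)$ divides $b_0(s)\prod_{k=0}^{k_0}(\ell s+\nu+k)$ for some $k_0$. By Corollary 2.2, the factors with $k\ge2(\ell-\nu)$ are prime to $b_{f,x}(s)$ and can be omitted. ∎

## 3. Theta functions and elliptic discriminants

Let $R$ be a reduced irreducible root system in a Euclidean space $\mathfrak t_{\mathbb R}$ of dimension $r$, normalized so that long roots have square length $2$. We write $\mathfrak t$ for the complexification, $Q^\vee$ for the coroot lattice and $\Lambda$ for the weight lattice. Let $\rho$ be the half sum of the positive roots, $\vartheta$ the highest root, and $\varpi_1,\dots,\varpi_r$ the fundamental weights. Put $n_0=1$ and $n_i=(\varpi_i,\vartheta)$. Then

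$$h=1+(\rho,\vartheta)=n_0+\dots+n_r .$$

We set $e^\lambda(z)=\exp(2\pi i(\lambda,z))$ and $q=\exp(2\pi i\tau)$.

The group $\Gamma=(Q^\vee\oplus Q^\vee)\rtimes W$ acts properly discontinuously on $Y=\mathbb C^*\times\mathfrak t\times\mathbb H$. Here $W$ acts on $\mathfrak t$, and

$$(\beta',\beta)\cdot(u,z,\tau)=\big(u\,q^{(\beta,\beta)/2}e^{\beta}(z),\ z+\beta'+\tau\beta,\ \tau\big).$$

An *invariant theta function of level $k$* is a holomorphic function $g(z,\tau)$ such that $u^kg$ is $\Gamma$-invariant. The elliptic Chevalley theorem is the following result of [Lo76], [BS78], [KP84] and [Sa90]; see also [Sat10, §§2–3].

**Theorem 3.1.** *The graded algebra of invariant theta functions is freely generated over $\mathcal O_{\mathbb H}$ by functions $\theta_0,\dots,\theta_r$ of levels $n_0,\dots,n_r$. The map*

$$\Phi:Y\to X=\mathbb C^{r+1}\times\mathbb H,\qquad \Phi(u,z,\tau)=(u^{n_0}\theta_0,\dots,u^{n_r}\theta_r,\tau),$$

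*identifies $Y/\Gamma$ with $X\setminus Z$, where $Z=\{0\}\times\mathbb H$.*

We use the notation $t_i$, $E$ of Section 2 on $X$, so that $\nu=h$. Up to a factor depending only on $\tau$, the Weyl–Kac denominator is $\delta=\delta_0\,\Pi$, where

$$\delta_0(z)=\prod_{\alpha>0}2\sin\pi(\alpha,z),\qquad \Pi(z,\tau)=\prod_{p\ge1}\prod_{\alpha\in R}\big(1-q^pe^\alpha(z)\big).$$

The function $u^h\delta$ is invariant under $Q^\vee\oplus Q^\vee$ and anti-invariant under $W$. It vanishes to first order on the hypersurfaces $(\alpha,z)=a+b\tau$ with $a,b\in\mathbb Z$, and nowhere else. These hypersurfaces are exactly the mirrors of the reflections in $\Gamma$.

**Definition 3.2.** The *elliptic discriminant* of $R$ is the polynomial $\Delta\in\mathcal O(\mathbb H)[t_0,\dots,t_r]$, of weight $2h$, such that $\Phi^*\Delta=u^{2h}\delta^2$. We put $D=\{\Delta=0\}$.

The next lemma collects facts that are essentially contained in [Lo76] and [Sa90].

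**Lemma 3.3.**

1. *At every point of $X\setminus Z$, the function $\Delta$ is, up to a unit and dummy variables, the discriminant of a reflection subgroup of $W$. At the points $\Phi(u,0,\tau)$ this subgroup is $W$.*
2. *For fixed $\tau$ we have $\Phi^*(dt_0\wedge\dots\wedge dt_r)=j(\tau)\,u^{h-1}\delta\;du\wedge dz$ with $j(\tau)\ne0$.*
3. *$D$ is free and satisfies (H1), with $\ell=2h$ and $m_i=n_i$.*

*Proof.* The stabilizer of a point of $Y$ maps injectively to $W$. In suitable local coordinates it acts linearly, on the sum of $\mathfrak t$ and a trivial representation of dimension two. The quotient is smooth by Theorem 3.1, so the stabilizer is generated by reflections. Locally, $\delta$ is a reduced equation of their mirrors. This proves (1).

It also shows that the Jacobian of $\Phi$ is $\delta$ times a unit. Write this Jacobian as $u^{h-1}\delta j$. Then $j$ does not depend on $u$ and is periodic in $z$ under $Q^\vee+\tau Q^\vee$. So it depends only on $\tau$, which proves (2).

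For (3), write $u=\exp(2\pi iv)$. The nondegenerate holomorphic metric $(dz,dz)-2\,dv\,d\tau$ is invariant under $\Gamma$ and under scaling of $u$. The gradients of $\tau,t_0,\dots,t_r$ are therefore $\Gamma$-invariant. They descend to vector fields on $X\setminus Z$ that are tangent to $D$, and these extend across $Z$ by Hartogs' theorem.

The gradient of $\tau$ is a nonzero constant multiple of $E$, and the gradient $\xi_i$ of $t_i$ satisfies $[E,\xi_i]=n_i\xi_i$. The determinant of these $r+2$ fields pulls back to a unit times the square of the Jacobian of $\Phi$. So it is a unit times $\Delta$ outside $Z$, and hence everywhere. Since $\Delta$ is reduced by (1), Saito's criterion [Sa80] shows that the fields form a basis. ∎

For $0\le c<1$, let $a(c)$ be the multiplicity of $-\frac12-c$ as a root of $b_W(s)$. Thus

$$a(0)=0,\qquad a(c)=\#\{i: cd_i\in\mathbb Z\}\quad\text{for }0<c<1 .$$

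**Proposition 3.4.** *For every $x\in Z$,*

$$b_W(s)\ \Big|\ b_{\Delta,x}(s)\ \Big|\ b_W(s)\prod_{k=0}^{2h-1}\Big(s+\frac12+\frac k{2h}\Big).$$

*Proof.* The points $\Phi(u,0,\tau)$ tend to $(0,\tau)$ as $u\to0$. The first divisibility therefore follows from Lemma 3.3(1) and Opdam's formula (1).

For the second, we check (H2) with $b_0=b_W$, whose roots lie in $(-\frac32,-\frac12)$. By Lemma 3.3(1), $D\setminus Z$ is locally quasi-homogeneous. Let $W'\subset W$ be a reflection subgroup. Multiplying the functional equations of its irreducible factors, we see that the Bernstein–Sato polynomial of its discriminant divides the product (1) formed with the degrees of $W'$.

By Springer's theorem [Sp74, Thm. 3.4], for $0<c<1$ the number $a(c)$ is the largest dimension of an $\exp(2\pi ic)$-eigenspace in $\mathfrak t$ of an element of $W$. The same holds for $W'$. So the product for $W'$ divides $b_W$. Now apply Theorem 2.3 with $\nu=h$ and $\ell=2h$. ∎

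## 4. Periods on the compact torus

It remains to show that each of the $2h$ additional factors occurs. We fix an integer $k$ with $0\le k<2h$ and put

$$c=\frac k{2h},\qquad s_k=-\frac12-c .$$

Let $T=\mathfrak t_{\mathbb R}/Q^\vee$, with Haar measure $dz$. The distributions

$$\mu_\kappa(\varphi)=\int_T\varphi\,|\delta_0|^{2\kappa}\,dz\qquad(\operatorname{Re}\kappa>0)$$

extend meromorphically to all $\kappa\in\mathbb C$ ([At70]). Let $m\ge0$ be the order of the pole at $\kappa=-c$, and let $\mu$ be the leading Laurent coefficient. It is a nonzero $W$-invariant distribution. For $c=0$ we have $m=0$ and $\mu=dz$.

**Lemma 4.1.** *We have $m\ge a(c)$.*

*Proof.* We may assume $c>0$. Consider the meromorphic family of tempered distributions $p_\kappa=\prod_{\alpha>0}|(\alpha,z)|^{2\kappa}$ on $\mathfrak t_{\mathbb R}$. The Macdonald–Mehta formula, proved in [Op89], states that

$$p_\kappa\big(e^{-(z,z)/2}\big)=C_1C_2^{\,\kappa}\prod_{i=1}^r\frac{\Gamma(1+d_i\kappa)}{\Gamma(1+\kappa)}$$

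with positive constants $C_1,C_2$. The right-hand side has a pole of order $a(c)$ at $-c$. So $p_\kappa$ has a pole of order at least $a(c)$ there.

The leading Laurent coefficient of $p_\kappa$ is a nonzero homogeneous distribution, so its support contains $0$. Near $0$, the distribution $\mu_\kappa$ differs from $p_\kappa$ by the $\kappa$-th power of a positive analytic function. The claim follows. ∎

The following lemma is the key to the lower bound. Its proof uses the integration by parts behind Heckman's differential-reflection operators [He91].

**Lemma 4.2.** *There is a dominant weight $\lambda$ with $\mu(e^\lambda)\ne0$ and $(\lambda,\vartheta)\le2c(h-1)$.*

*Proof.* Since $\mu\neq0$, some Fourier coefficient $\mu(e^\lambda)$, $\lambda\in\Lambda$, is nonzero. Choose such a $\lambda$ of minimal length. By $W$-invariance we may take it dominant.

Put $\phi_\alpha=(1+e^{-\alpha})/(1-e^{-\alpha})$. For $\operatorname{Re}\kappa\gg0$, the integral over $T$ of the gradient of $e^\lambda|\delta_0|^{2\kappa}$ vanishes. This gives the following identity in $\mathfrak t$:

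$$\mu_\kappa(e^\lambda)\,\lambda+\kappa\sum_{\alpha>0}\mu_\kappa(\phi_\alpha e^\lambda)\,\alpha=0 .$$

The reflection $s_\alpha$ preserves $\mu_\kappa$ and changes the sign of $\phi_\alpha$. So we may replace $\phi_\alpha e^\lambda$ by $\frac12\phi_\alpha(e^\lambda-e^{s_\alpha\lambda})$. This function is zero if $(\lambda,\alpha)=0$. Otherwise it equals

$$\tfrac12\big(e^\lambda+e^{s_\alpha\lambda}\big)+\sum_{0<p<(\lambda,\alpha^\vee)}e^{\lambda-p\alpha}.$$

The identity now involves only trigonometric polynomials. We continue it to $\kappa=-c$ and take the leading Laurent coefficient. The weights $\lambda-p\alpha$ in the last sum are shorter than $\lambda$, so they contribute nothing. Dividing by $\mu(e^\lambda)$, we obtain

$$\lambda=c\sum_{\alpha>0,\ (\lambda,\alpha)>0}\alpha .$$

Since $(\alpha,\vartheta)\ge0$ for every positive root $\alpha$, we get $(\lambda,\vartheta)\le2c(\rho,\vartheta)=2c(h-1)$. ∎

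The function $\Pi$ has no zeros on $T$, and we define $\log\Pi$ there by taking the principal branch in each factor. For an invariant theta function $g$ of level $k$, consider the period

$$I_g(s,\tau)=\mu_{s+1/2}\big(g\,\Pi^{2s+1}\big).$$

It is meromorphic in $s$. Let

$$A=\{z\in\mathfrak t_{\mathbb R}\text{ dominant}:(\vartheta,z)\le1\}$$

be the fundamental alcove. The function $\delta_0$ is positive in its interior and vanishes on its boundary. For $\operatorname{Re}s\gg0$ we have $I_g=|W|\int_Ag\,\delta^{2s+1}dz$.

**Proposition 4.3.** *There is an invariant theta function $g$ of level $k$ such that, for all $\tau$ outside a discrete subset of $\mathbb H$, the function $I_g(\,\cdot\,,\tau)$ has a pole of order exactly $m$ at $s_k$.*

*Proof.* For $k=0$ take $g=1$ and $\lambda=0$. For $k>0$ take $\lambda$ as in Lemma 4.2 and put

$$g=\frac1{|W|}\sum_{w\in W}\ \sum_{\beta\in Q^\vee}q^{(\lambda,\beta)+k(\beta,\beta)/2}\,e^{w(\lambda+k\beta)} .$$

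This is an invariant theta function of level $k$.

By Lemma 4.2, the point $\lambda/(2c(h-1))$ lies in $A$. Every point of $A$ is at least as close to $0$ as to any other point of $Q^\vee$. Hence for $\beta\ne0$

$$-(\lambda,\beta)\le c(h-1)(\beta,\beta)<k(\beta,\beta)/2 .$$

So the exponents of $q$ are integers, and they are positive for $\beta\ne0$. Thus $g$ is holomorphic in $q$ on the unit disc, with value $|W|^{-1}\sum_we^{w\lambda}$ at $q=0$.

The coefficient of $(s-s_k)^{-m}$ in $I_g$ is $\mu(g\,\Pi^{-2c})$, and there are no terms of higher pole order. This coefficient is holomorphic in $q$ on the unit disc, and its value at $q=0$ is $\mu(e^\lambda)\ne0$. So its zeros are isolated. ∎

We now compare these periods with the functional equation.

**Proposition 4.4.** *Let $b(s)$ be the Bernstein–Sato polynomial of $\Delta$ at $(0,\tau_0)$, and let $g$ be an invariant theta function of level $k<2h$. For all $\tau$ near $\tau_0$, the function*

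$$\frac{b(s)\,I_g(s,\tau)}{2hs+h+k}$$

*is holomorphic on $\operatorname{Re}s>-\frac32$.*

*Proof.* Choose $P\in\mathcal D[s]$ near $(0,\tau_0)$ with $b(s)\Delta^s=P\Delta^{s+1}$. The equation still holds if we replace $P$ by its homogeneous component of weight $-2h$. The coefficients of $P$ are then polynomials in $t$, holomorphic for $\tau$ in a disc $U$ around $\tau_0$. So the equation holds on $\mathbb C^{r+1}\times U$.

Let $G$ be the polynomial of weight $k$ with $\Phi^*G=u^kg$. Write the operator $GP$ with all $\partial_{t_i}$ on the left. A term containing no $\partial_{t_i}$ would have nonnegative weight, whereas $GP$ has weight $k-2h<0$. Therefore

$$GP=\sum_i\partial_{t_i}P_i$$

with operators $P_i$ of weight $k-2h+n_i$.

Put $dt=dt_0\wedge\dots\wedge dt_r$, and let $d_t$ be the exterior derivative with $\tau$ fixed. Then

$$b(s)\,G\Delta^s\,dt=d_t\eta,\qquad \eta=\sum_i(P_i\Delta^{s+1})\,\iota_{\partial_{t_i}}dt .$$

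The form $\eta$ has weight $2hs+h+k$. Contracting with $E$ gives

$$b(s)\,G\Delta^s\,\iota_Edt=(2hs+h+k)\,\eta-d_t\iota_E\eta .$$

We pull this identity back by $\sigma:A\to X$, $\sigma(z)=\Phi(1,z,\tau)$, using the branch $\sigma^*\Delta^s=\delta_0^{2s}\Pi^{2s}$. For $\operatorname{Re}s\gg0$ the form $\sigma^*\iota_E\eta$ is of class $C^1$ and vanishes on $\partial A$. Stokes' theorem and Lemma 3.3(2) yield

$$\frac{j(\tau)}{|W|}\,b(s)\,I_g(s,\tau)=(2hs+h+k)\int_A\sigma^*\eta .\tag{5}$$

It remains to show that the last integral extends holomorphically to $\operatorname{Re}s>-\frac32$.

Let $y=(y_1,\dots,y_r)$ be the fundamental characters of $R$. They identify $(\mathfrak t/Q^\vee)/W$ with $\mathbb C^r$, and $dy=dy_1\wedge\dots\wedge dy_r$ is a nonzero constant multiple of $\delta_0\,dz$. The functions $\theta_i$, $\Pi$ and $\Delta_1=\delta^2$ are holomorphic in $(y,\tau)$. So $\Phi$ factors through a map $\Psi(u,y,\tau)$, with $\Psi^*\Delta=u^{2h}\Delta_1$.

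By Lemma 3.3(2), the Jacobian of $\Psi$ is a nonzero constant multiple of $j(\tau)u^{h-1}\Pi$. Hence $\Psi$ is a local isomorphism near $\mathbb C^*\times y(A)\times U$, and the $P_i$ pull back to holomorphic differential operators there. The operator $u\partial_u$ acts on $\Psi^*\Delta^{s+1}$ by the scalar $2h(s+1)$. The restriction of $\Psi^*\eta$ to $u=1$ is therefore a finite sum

$$\sum_{J,p}\partial_y^J\partial_\tau^p\big(\varphi_{J,p}\,\Delta_1^{s+1}\big)\,dy ,$$

where the $\varphi_{J,p}$ are holomorphic near $y(A)\times U$ and polynomial in $s$.

For $\operatorname{Re}s\gg0$, the terms with $J\ne0$ integrate to zero over $A$, again by Stokes' theorem. Up to a constant, we are left with

$$\int_A\sigma^*\eta=\sum_p\partial_\tau^p\int_A\varphi_{0,p}\,\Pi^{2s+2}\,\delta_0^{2s+3}\,dz .$$

For $\operatorname{Re}s>-\frac32$ and $\tau\in U$, the integrands on the right are bounded on $A$, locally uniformly in $(s,\tau)$. So the right-hand side is holomorphic in this region, and the claim follows from (5). ∎

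**Theorem 4.5.** *For every $x\in Z$ we have*

$$b_{\Delta,x}(s)=b_W(s)\prod_{k=0}^{2h-1}\Big(s+\frac12+\frac k{2h}\Big).$$

*Proof.* By Proposition 3.4, it suffices to show that for $0\le k<2h$ the polynomial $b_{\Delta,x}$ vanishes at $s_k$ to order at least $a(c)+1$, where $c=k/2h$.

Write $x=(0,\tau_0)$. Take $g$ as in Proposition 4.3, and choose $\tau$ near $\tau_0$ outside the exceptional discrete set. Then $I_g(s,\tau)/(2hs+h+k)$ has a pole of order $m+1$ at $s_k$. Since $s_k>-\frac32$, Proposition 4.4 shows that $b_{\Delta,x}$ vanishes there to order at least $m+1$. Finally, $m\ge a(c)$ by Lemma 4.1. ∎

**Remark:** For $R=A_1$, the divisor $D$ is a family of four concurrent lines with varying cross-ratio, as in the non-Koszul example studied in [CN02]. The theorem gives $(s+1)^2(s+\frac12)(s+\frac34)(s+\frac54)$. Four fixed lines have the additional root $-\frac32$. Thus it is essential that the operators in the functional equation may involve $\partial_\tau$.

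## 5. Discriminants of hypersurface singularities

Let $F$ be a germ of holomorphic function with an isolated singularity. We write $\Delta_F$ for a reduced equation of the discriminant $D_F$ of a miniversal deformation of $\{F=0\}$. The germ $D_F$ does not change when squares of new variables are added to $F$.

We will use openness of versality in the following form (see [Lo84]). If $F$ deforms to a singularity $F'$, then there are points arbitrarily close to the origin at which $D_F$ is the product of $D_{F'}$ with a smooth germ.

By [Lo78], if $F$ is simple elliptic of type $\widetilde E_r$, then $D_F$ is isomorphic to the germ, at a point of $Z$, of the divisor $D$ of Definition 3.2 for $R=E_r$. The relevant numbers are listed below, where $b$ denotes the polynomial of Theorem 4.5.

| type | $d_1,\dots,d_r$ | $2h$ | $\deg b$ | multiplicity of $-1$ |
|---|---|---|---|---|
| $\widetilde E_6$ | $2,5,6,8,9,12$ | $24$ | $60$ | $5$ |
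| $\widetilde E_7$ | $2,6,8,10,12,14,18$ | $36$ | $99$ | $8$ |
| $\widetilde E_8$ | $2,8,12,14,18,20,24,30$ | $60$ | $180$ | $9$ |

**Corollary 5.1.** *If $F$ is simple elliptic, then $b_{\Delta_F,0}(s)$ is the polynomial of Theorem 4.5 for the corresponding root system. If $F$ is any non-simple singularity, then $b_{\Delta_F,0}(s)$ is divisible by one of these three polynomials. In particular, $F$ is simple if and only if $b_{\Delta_F,0}(-\frac12)\ne0$.*

*Proof.* The first statement is Theorem 4.5. A non-simple singularity deforms to a simple elliptic one ([AGV85, §15]), which gives the second. For a simple singularity, $-\frac12$ is not a root by (1). ∎

We turn to the logarithmic comparison theorem. A divisor germ $D$ satisfies it if the inclusion $\Omega^\bullet(\log D)\to\Omega^\bullet(*D)$ is a quasi-isomorphism on some neighbourhood of the origin. This property is unaffected by smooth factors. If a free divisor satisfies it, then some logarithmic vector field vanishes at the origin and has a linear part of nonzero trace. This criterion goes back to [CMNC02]; for both statements see [dV25, Lemma 2.4 and Thm. 2.18].

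**Lemma 5.2.** *Suppose that $F$ is not quasi-homogeneous. Then every logarithmic vector field along $D_F$ vanishes at the origin and has nilpotent linear part.*

*Proof.* After splitting off squares we may assume that $F\in\mathfrak m^3$. Let $\widetilde F=F+\sum t_ie_i$, where the $e_i$ form a basis of $T^1=\mathcal O/(F,\partial F)$.

A logarithmic vector field $\xi$ lies in the kernel of the Kodaira–Spencer map ([Lo84, Ch. 6]). This means that $\xi(\widetilde F)=a\widetilde F+\zeta(\widetilde F)$ for a function $a$ and a vertical vector field $\zeta$. Denote their restrictions to $t=0$ by $a_0$ and $\zeta_0$. Setting $t=0$ gives $\xi(0)=0$ and $\zeta_0(F)=-a_0F$. The terms of first order in $t$ show that the linear part of $\xi$ is the endomorphism of $T^1$ induced by $\zeta_0+a_0$.

The field $\zeta_0$ vanishes at the origin, since the singularity is isolated. We now argue as in [Sa71]. In suitable formal coordinates, the semisimple part of $\zeta_0$ is $\sum w_ix_i\partial_{x_i}$. After multiplying $F$ by a formal unit, we have $\sum w_ix_i\partial_{x_i}F=wF$ for a constant $w$ (see [dV25, Prop. 2.17]).

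If $w\ne0$, then $F\in(\partial F)$, and $F$ is quasi-homogeneous by [Sa71]. So $w=0$. The partial derivatives of $F$ form a regular sequence, so $w_ix_i\in(\partial F)\subset\mathfrak m^2$, and all $w_i$ vanish. Thus $\zeta_0$ has nilpotent linear part, and consequently $a_0(0)=0$. It follows that $\zeta_0+a_0$ is nilpotent on $T^1$. ∎

**Theorem 5.3.** *The discriminant $D_F$ satisfies the logarithmic comparison theorem if and only if $F$ is simple or simple elliptic.*

*Proof.* Suppose that $F$ is simple or simple elliptic. Then at each of its points, $D_F$ has an equation of positive weight for some system of nonnegative weights. In the simple case this is classical, and in the simple elliptic case it follows from Lemma 3.3. The comparison theorem holds for such free divisors by [CMN96] and [CMN23, Thm. 3.14].

Now let $F$ be neither simple nor simple elliptic. By Lemma 5.2, the trace criterion and openness of versality, it suffices to show that $F$ deforms to a singularity that is not quasi-homogeneous. We may assume that $F$ itself is quasi-homogeneous of weight $1$, with Euler field $\chi$.

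By [Sa74], the socle of the Milnor algebra has weight less than $1$ exactly for the simple singularities, and weight $1$ exactly for the simple elliptic ones. So a monomial basis of the Milnor algebra of $F$ contains a monomial $e$ of weight $w>1$.

For $\varepsilon\ne0$, the germ $F'=F+\varepsilon e$ is semi-quasi-homogeneous, and its Milnor algebra has the same monomial basis ([AGV85, §12]). From

$$\chi(F')-F'=\varepsilon(w-1)e$$

we conclude that $F'\notin(\partial F')$. Hence $F'$ is not quasi-homogeneous. ∎

**Remark:** For the remaining singularities, beginning with the cusps $T_{p,q,r}$, Corollary 5.1 gives only a factor of the Bernstein–Sato polynomial. By Lemma 5.2, the discriminant of a cusp has no Euler field at the origin, so the argument of Section 2 does not apply to it.
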